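\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{question*}{Question}
\newtheorem*{rmk*}{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\BW}{BW}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\TwMod}{TwMod}
\DeclareMathOperator{\crit}{crit}
\newcommand{\GL}{\mathrm{GL}}
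\newcommand{\gl}{\mathrm{gl}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\longto}{\longrightarrow}

\title{Critical Values of Twists and the Brauer Groups of Lubin--Tate Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hopkins and Lurie computed the Brauer group of a Lubin--Tate spectrum $E$ at an odd prime $p$ up to an infinite sequence of extension problems. We solve these extension problems at every height. We regard modules over a Morava K-theory as twisted modules over the classifying space of a torus, attach a $p$-adic analytic function to the twist, and show that its critical value defines a homomorphism on $\Br(E)$ whose kernel is the torsion subgroup. It turns out that $\Br(E)$ has no $p$-torsion, with one exception: at height one and $p=3$ there is a copy of $\bZ/3$ when the Hasse invariant is a square. For finite residue fields we determine the group explicitly. For instance, the $K(1)$-local Brauer group of $3$-adic K-theory is $\bZ/12\times\bZ_3$.
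\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background and Aim}

Let $E$ be the Lubin--Tate spectrum of a formal group of height $n$ over a perfect field $\kappa$ of odd characteristic $p$, and let $\fm\subset\pi_0E$ be the maximal ideal. The quotient of $E$ by $\fm$ is a Morava K-theory. It has uncountably many $\bE_1$-algebra structures, and many of them are Azumaya algebras in $K(n)$-local $E$-modules \cite{BL,An}. In order to organize these structures, Hopkins and Lurie studied the Brauer group $\Br(E)$ of the $\infty$-category of $K(n)$-local $E$-modules. Their main theorem \cite{HL} is a splitting
\[
\Br(E)\cong \BW(\kappa)\times\Br'(E)\,,
\]
where $\BW(\kappa)$ is the Brauer--Wall group and $\Br'(E)$ is the limit of a tower of abelian groups with layers
\[
\fm^2/\fm^3\,,\quad \fm^3/\fm^4\,,\quad \fm^4/\fm^5\,,\quad\dots
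\]
The layers do not determine the group. Already for $p$-adic K-theory they allow both $\bZ_p$ and an infinite product of copies of $\bZ/p$.

\begin{question*}
What is the group $\Br'(E)$? Is it isomorphic to the additive group $\fm^2$?
\end{question*}

The later work that we know of concerns other Brauer groups, such as the \'etale-locally trivial classes of periodic ring spectra \cite{AMS} and the $K(1)$-local classes that are split by $p$-adic K-theory \cite{Mo}. It leaves this question open.

We answer it using twisted spectra, in the form given to Douglas' theory \cite{Do} by Hedenlund and Moulinos \cite{HM}. A twist on a space $B$ is a local system of invertible categories. Its category of sections is at the same time a limit, a colimit, and the category of modules over a Thom spectrum. Hedenlund and Moulinos use this to build a functorial formalism for Floer homotopy theory. We use it to trade questions about algebras for questions about twists, which can be added, restricted, and extended over larger spaces.

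When $B$ is a product of copies of $\bC P^\infty$, the rational characteristic classes of a twist $\tau$ form a power series $w_\tau$, which we call its \emph{potential}. Twisted modules then behave like matrix factorizations of $w_\tau$. Up to a Clifford algebra, matrix factorizations near a nondegenerate critical point only remember the critical value. The aim of this paper is to prove the corresponding statement for Brauer classes.

\subsection*{Main Results}

Write $\pi_0E=W(\kappa)[[z_2,\dots,z_n]]$, and let
\[
\bA=W(\kappa)\langle z_2/p,\dots,z_n/p\rangle[1/p]
\]
be the ring of analytic functions on the closed polydisc of radius $|p|$. Its Gauss valuation $v$ extends the $\fm$-adic valuation of $\pi_0E$. At height one, $\bA$ is just $W(\kappa)[1/p]$.

An $E$-algebra $K$ is \emph{atomic} if $\pi_*K=\pi_*E/\fm$. Every atomic algebra is the Thom algebra $A_\tau$ of a twist $\tau$ on $(\bC P^\infty)^n$. It is Azumaya precisely when the Hessian of $w_\tau$ is invertible, and then $w_\tau$ has a unique small critical point.

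\begin{mainthm}\label{thm:A}
There is a unique homomorphism
\[
\crit:\Br(E)\longto\bA\,,
\]
compatible with passage to the algebraic closure of $\kappa$, that sends the class of each atomic Azumaya algebra $A_\tau$ to the critical value of $w_\tau$.
\end{mainthm}

This homomorphism solves the extension problems.

\begin{mainthm}\label{thm:B}
The kernel of $\crit$ is the torsion subgroup of $\Br(E)$. Moreover:
\begin{enumerate}
\item The group $\Br'(E)$ is torsion-free, unless $p=3$, $n=1$, and the Hasse invariant of the formal group is a square in $\kappa$. In that case its torsion subgroup is $\bZ/3$.
\item The image of $\crit$ is a closed subgroup $\cV\subset\bA$ on which $v\geq2$. The $k$th graded piece of $\cV$ for the valuation is $\fm^k/\fm^{k+1}$ for all $k\geq3$, and also for $k=2$ if $p\geq5$.
\end{enumerate}
In particular, if $n=1$ and $p\geq5$, then $\crit$ is an isomorphism from $\Br'(E)$ to $p^2W(\kappa)$.
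\end{mainthm}

\begin{mainthm}\label{thm:C}
Let $\kappa$ be a field with $p^f$ elements. Then
\[
\Br'(E)\cong
\begin{cases}
\prod_{\bN}\bZ_p & \text{if } n\geq2,\\
\bZ/3\times\bZ_3^f & \text{if $n=1$, $p=3$, and the Hasse invariant is a square,}\\
\bZ_p^f & \text{otherwise.}
\end{cases}
\]
\end{mainthm}

So for finite $\kappa$, the group $\Br'(E)$ is abstractly isomorphic to $\fm^2$ in all but one family of cases, and that family contains $3$-adic K-theory.

The difficulty in Theorem~\ref{thm:A} is that the potential depends on a presentation of the algebra. We deal with this in two steps. First, two presentations of an atomic algebra extend to one twist on the product of their base spaces. The critical locus of this twist is a polydisc through both critical points, so the critical values agree. Second, a tensor product of atomic algebras becomes atomic after a deformation over a power series ring $E[[y]]$. There we can prove a Morse lemma, which gives additivity.

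\begin{rmk*}
Several ingredients are due to others. The description of atomic algebras as Thom spectra, and their classification by obstruction theory, are in \cite{HL} and build on \cite{An,St}. The Azumaya criterion and the formula for Hochschild cohomology in Section~\ref{sec:locus} go back to \cite{BL,An,HL}. We include proofs of these facts because we need them in a particular form. The expectation that a Brauer class should be a critical value is also not ours, and we attribute it to the conjectural discussion of atomic classes at the end of \cite{HL}. The new content is the invariance and additivity of the critical value, and the computation of its kernel.
\end{rmk*}

\begin{rmk*}
As in the main theorem of \cite{HL}, the prime is odd throughout. We prove nothing for $p=2$, where the estimates of Section~\ref{sec:potentials} fail.
\end{rmk*}

\subsection*{Terminology and Notation}

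\begin{itemize}
\item A \emph{base} is an $\bE_\infty$-ring $R$ with $\pi_*R=R_0[u^{\pm1}]$, where $|u|=2$ and $R_0=W(\kappa)[[z_2,\dots,z_N]]$. We put $z_1=p$ and write $\fm=(z_1,\dots,z_N)$. The element $u$ is fixed, and maps of bases preserve it. The letter $E$ always denotes a Lubin--Tate spectrum, for which $N=n$.
\item Algebras are $\bE_1$-algebras, and tensor products are taken over the base. An $R$-algebra $K$ is \emph{atomic} if its unit identifies $\pi_*K$ with $\kappa[u^{\pm1}]$.
\item Elements of $\fm$ are \emph{parameters} if they form a basis of $\fm/\fm^2$. A \emph{form of degree $k$} is an element of $\fm^k/\fm^{k+1}$, that is, a homogeneous polynomial over $\kappa$ in any parameters.
\item A bar, as in $\bar E$, denotes base change to the Lubin--Tate spectrum over an algebraic closure $\bar\kappa$.
\end{itemize}

\section{Preliminaries}

In this section we state the facts about twisted modules and Azumaya algebras that we take from the literature, and we set up the rings of analytic functions.

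\subsection{Twisted modules}\label{sec:twisted}

We only need twists that factor through the universal cover of $B\Pic(R)$. So a \emph{twist} on a space $B$ is a map $\tau:B\to B^2\GL_1(R)$, viewed as a local system of invertible $R$-linear categories, and
\[
\TwMod(B,\tau)=\lim_{b\in B}\tau(b)\simeq\operatorname*{colim}_{b\in B}\tau(b)\,.
\]
We write $\tau+\sigma$ for the sum of two twists on the same space, and $\tau\boxplus\sigma$ for the external sum on a product. The following facts are in \cite[\S\S1.5, 3.4, 3.5, 3.7, 6.1]{HM}, where they are stated over the sphere with proofs that apply to any $\bE_\infty$-ring. For the second, see also \cite{Do} and \cite[Theorem~7.13]{CCRY}.

\begin{enumerate}
\item[(T1)] For an $R$-linear category $\mathcal C$, we have $\TwMod(B,\tau)\otimes\mathcal C\simeq\lim_b\tau(b)\otimes\mathcal C$. Mapping spectra in this category are limits of fiberwise mapping spectra. Untwisted local systems of $R$-modules act on it, and the projection formula holds.
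\item[(T2)] Let $B$ be connected with base point $i:*\to B$. Then $\TwMod(B,\tau)$ is the category of left modules over the Thom algebra $A_\tau$ of $\Omega\tau$, with $i^*$ as the forgetful functor. The formation of $A_\tau$ commutes with base change, and $A_{\tau\boxplus\sigma}\simeq A_\tau\otimes A_\sigma$.
\item[(T3)] The dual of $\TwMod(B,\tau)$ is $\TwMod(B,-\tau)$. In particular, $A_{-\tau}$ is Morita equivalent to $A_\tau^{\op}$.
\end{enumerate}

\subsection{Azumaya algebras}\label{sec:azumaya}

Following \cite[\S2]{HL}, an $E$-algebra $A$ is \emph{Azumaya} if it is a nonzero perfect $E$-module and the map $A\otimes A^{\op}\to\End_E(A)$ is an equivalence. Two algebras are \emph{Morita equivalent} if their categories of $K(n)$-local modules are $E$-linearly equivalent. Among perfect algebras, being Azumaya is a Morita invariant property. The Morita classes of Azumaya algebras form the group $\Br(E)$. For any nonzero perfect module $P$, the algebra $\End_E(P)$ is Morita equivalent to $E$ by way of $P$.

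Let $F=E/z_1\otimes\dots\otimes E/z_n$, with Bockstein operations $Q_i:F\to\Sigma F$.

\begin{theorem}[\cite{St}, \cite{JW}, {\cite[\S3]{An}}]\label{thm:products}
The module $F$ has a homotopy commutative and associative unital product $\mu_0$. The homotopy associative unital products on $F$ are the maps
\[
\mu_\beta=\mu_0\circ\prod_{i,j}(1+\beta_{ij}u\,Q_i\otimes Q_j)\,,\qquad\beta\in\kappa^{n\times n}\,.
\]
Each of them extends to an $\bE_1$-algebra structure.
\end{theorem}

We identify $\BW(\kappa)$ with the Brauer group of graded Azumaya algebras over $\kappa[u^{\pm1}]$. It is a torsion group. If $\kappa$ is algebraically closed, then it has order $2$, and a graded Azumaya algebra is a graded matrix algebra exactly when its dimension is a square \cite{Wa}.

Homology with coefficients in $(F,\mu_0)$ is symmetric monoidal, so it defines a homomorphism $\Br(E)\to\BW(\kappa)$. The group $\Br'(E)$ is its kernel. Every element of $\BW(\kappa)$ is the image of an Azumaya algebra that is free as an $E$-module \cite[\S9]{HL}; see also \cite{BRS,GL}. By part (3) of the next lemma, these \emph{free} algebras provide the splitting of $\Br(E)$ quoted in the introduction.

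\begin{lemma}\label{lem:morita}
\leavevmode
\begin{enumerate}
\item Let $A$ be a perfect $E$-algebra with $\fm\cdot\pi_*A=0$. Then $A$ is Morita equivalent to an atomic algebra if and only if $\pi_*A$ is a graded matrix algebra over $\kappa[u^{\pm1}]$.
\item Morita equivalent atomic algebras are isomorphic.
\item If $A$ is free and $\pi_*A/\fm$ is a graded matrix algebra, then $[A]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All modules over an algebra as in (1) are $K(n)$-local. If $\pi_*A$ is a matrix algebra, then an idempotent of rank one cuts out a compact generator with atomic endomorphism algebra. Conversely, every module over an atomic algebra $K$ is a sum of copies of $K$ and $\Sigma K$. So the endomorphisms of a compact generator form a matrix algebra on homotopy groups. This proves (1). It also proves (2), since $K$ and $\Sigma K$ are the only indecomposable modules.

For (3), lift an idempotent of rank one to $e\in\pi_0A$. The map $A\to\End_E(Ae)$ of finite free modules is an isomorphism modulo $\fm$, hence an equivalence.
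\end{proof}

\subsection{Analytic functions}

For a base $R$, put $\bA=\bA_R=W(\kappa)\langle z_2/p,\dots,z_N/p\rangle[1/p]$, with the Gauss valuation $v$ for which $v(z_i)=1$ for all $i$. This complete ring contains $R_0$. Its associated graded ring is $\kappa[z_1^{\pm1},z_2,\dots,z_N]$, which contains the forms of every degree.

Let $\bA\langle s\rangle$ be the ring of power series $\sum c_\alpha s^\alpha$ in $s=(s_1,\dots,s_r)$ with $v(c_\alpha)+|\alpha|\to\infty$. We extend $v$ to it by setting $v(s_i)=1$. Its elements can be evaluated at points of the \emph{polydisc} $\{s\in\bA^r: v(s_i)\geq1\}$. We write $O(k)$ for any term of valuation at least $k$.

Since $p$ is odd, we have $j-v(j)\geq2$ for all integers $j\geq2$. This has two consequences. First, $\log(1+x)=x+O(v(x)+1)$ whenever $v(x)\geq1$. Second, the logarithm of a formal group law over $R_0$ has the form $s=\sum b_jt^j/j$ with $b_j\in R_0$ and $b_1=1$, so that $s=t+O(2)$. It therefore identifies $\bA\langle s\rangle$ with $\bA\langle t\rangle\supset R_0[[t]]$, and we may use either $s$ or $t$ as a coordinate on the polydisc.

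\section{Potentials}\label{sec:potentials}

In this section we attach a power series to each twist on the classifying space of a torus, and we estimate its critical value. The last subsection treats a cubic term that only matters at the prime $3$.

\subsection{Twists on classifying spaces of tori}

Let $B=K(\bZ^r,2)=(\bC P^\infty)^r$. We have $H^*(B)=\bZ[s_1,\dots,s_r]$. Fix a complex orientation of $R$, so that $R^0(B)=R_0[[t_1,\dots,t_r]]$. We normalize it so that the Chern character identifies $s_i$ with the formal logarithm of $t_i$.

A twist on $B$ is said to have \emph{rank} $r$. It has \emph{order at least $k$} if it is trivial on the $(2k-2)$-skeleton. Let $L_k$ be the group of homotopy classes of such twists. The cells of $B$ and the homotopy groups of $\Sigma^2\gl_1R$ are even, so the Atiyah--Hirzebruch spectral sequence collapses. We obtain the following description.
\begin{itemize}
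\item The group $L_1$ of all twists is the limit of the quotients $L_1/L_k$.
\item We have $L_1/L_2=(R_0^\times)^r$. The image $(a_1,\dots,a_r)$ of a twist is its \emph{linear term}.
\item For $k\geq2$, the quotient $L_k/L_{k+1}$ is the group of homogeneous polynomials of degree $k$ in $s$ over $R_0$. Here $\pi_{2k-2}R$ is trivialized by $u^{k-1}$. The image $\delta_k$ of $\delta\in L_k$ is its \emph{leading coefficient}.
\end{itemize}

From now on, \emph{all linear terms are assumed to lie in $1+\fm$}, and we write $a_i=1+x_i$. The torus $\Omega B$ is the product of its coordinate circles, so as a unital $R$-module
\begin{equation}\label{eq:koszul}
A_\tau\simeq R/x_1\otimes\dots\otimes R/x_r\,.
\end{equation}
We call $\tau$ \emph{atomic} if $x_1,\dots,x_r$ are parameters. In that case $A_\tau$ is atomic.

One base other than $E$ will be used. Let $E[[y]]$ be the completion of $E\otimes\bS[\bN^m]$ at the maximal ideal generated by $\fm$ and the generators $y_1,\dots,y_m$. It comes with $\bE_\infty$-maps $E\to E[[y]]\to E$ whose composite is the identity, and the second one sets $y=0$. Put $J=(y_1,\dots,y_m)$. A \emph{$J$-twist} is a twist over $E[[y]]$ that becomes trivial at $y=0$. The $J$-twists form a direct summand of all twists, and the description above applies to them with coefficients in $J$.

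\subsection{The potential of a twist}

\begin{construction}
A twist $\tau$ has rational characteristic classes in $H^{2d}(B;\pi_{2d-2}R\otimes\bQ)$ for $d\geq2$. We view them as homogeneous polynomials $w_{\tau,d}\in R_0[1/p][s]$, and we put $w_{\tau,1}=\sum_i\log(a_i)s_i$. The \emph{potential} of $\tau$ is
\[
w_\tau=\sum_{d\geq1}w_{\tau,d}\,.
\]
It is additive in $\tau$, and natural in the torus and in the base. If $\delta\in L_k$ with $k\geq2$, then $w_\delta$ begins with $\delta_k$.
\end{construction}

Denominators are bounded by the classical argument with Adams operations.

\begin{lemma}\label{lem:denominators}
The potential lies in $\bA\langle s\rangle$, and the following holds.
\begin{enumerate}
\item The polynomials $w_{\tau,2}$ and $pw_{\tau,3}$ have coefficients in $R_0$. We have $v(w_\tau)\geq2$ and
\[
w_\tau=w_{\tau,1}+w_{\tau,2}+w_{\tau,3}+O(3)\,.
\]
If $p\geq5$, then $w_{\tau,3}=O(3)$.
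\item If $\delta\in L_k$ with $k\geq2$, then $w_\delta=\delta_k+O(k+1)$. If $\delta$ is also a $J$-twist, then $w_\delta=\delta_k+O(k+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be an integer that is a primitive root modulo $p^2$, and let $[\lambda]:B\to B$ be multiplication by $\lambda$. It acts by $\lambda^j$ on $L_j/L_{j+1}$, and it multiplies the degree $j$ part of a potential by $\lambda^j$.

Let $\delta\in L_k$ with $k\geq1$, and let $d=k+e$ with $e\geq1$. The twist $\prod_{j=k}^{d-1}([\lambda]^*-\lambda^j)\delta$ has order at least $d$, and its leading coefficient is $\prod_j(\lambda^d-\lambda^j)w_{\delta,d}$. Hence $p^{\nu(e)}w_{\delta,d}$ has coefficients in $R_0$, or in $J$ for a $J$-twist, where
\[
\nu(e)=\sum_{i=1}^ev(\lambda^i-1)=\Big\lfloor\frac{e}{p-1}\Big\rfloor+v\Big(\Big\lfloor\frac{e}{p-1}\Big\rfloor!\Big)<\frac{3e}{4}\,.
\]
So $v(w_{\delta,d})\geq k+e-\nu(e)$, with a gain of $1$ for a $J$-twist.

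The integer $e-\nu(e)$ tends to infinity, and it is at least $1$ for all $e\geq1$. This gives convergence and (2). It is at least $2$ for $e\geq3$, and also for $e=2$ if $p\geq5$. Moreover $\nu(1)=0$ and $\nu(2)\leq1$. Taking $k=1$ gives (1), since $v(w_{\tau,1})\geq2$.
\end{proof}

The derivatives of the potential have an integral description. Let $e_i:S^2\to B$ be the $i$th generator of $\pi_2B$. The composite
\[
S^2\times B\xrightarrow{e_i\times1}B\times B\xrightarrow{+}B\xrightarrow{\tau}B^2\GL_1(R)
\]
defines an element
\[
g_i\in\pi_2\big(\Map(B,B^2\GL_1(R)),\tau\big)=R^0(B)^\times=R_0[[t]]^\times
\]
with constant term $a_i$. This construction commutes with restriction to a product of factors of $B$ that includes the $i$th one.

\begin{lemma}\label{lem:gradient}
We have $\partial w_\tau/\partial s_i=\log g_i$.
\end{lemma}

\begin{proof}
The pullback of a polynomial $w\in H^*(B;\bQ)$ to $S^2\times B$ is $1\times w+[S^2]\times\partial w/\partial s_i$. So the terms of positive degree in $\partial w_\tau/\partial s_i$ are the rational characteristic classes of $g_i$, viewed as a class in the cohomology theory $\gl_1R$.

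For a unit $g$ with constant term $1$, these classes are the components of the logarithm of the Chern character of $g$. Indeed, both constructions are represented by H-maps from the identity component of $\GL_1(R)$ to its rationalization, and the two maps agree on homotopy groups. The constant terms agree by definition.
\end{proof}

\begin{definition}
The \emph{Hessian} $H=H_\tau$ is the symmetric matrix over $\kappa$ obtained by reducing the Hessian of $w_{\tau,2}$ modulo $\fm$. The twist is \emph{nondegenerate} if $H$ is invertible. In that case we put
\[
q_\tau=-\tfrac12\,x^{T}H^{-1}x\in\fm^2/\fm^3\,.
\]
\end{definition}

By adding twists of order $2$, we can realize any symmetric matrix together with any linear term. Lemma~\ref{lem:gradient} gives
\begin{equation}\label{eq:linear}
g_i-1\equiv x_i+\sum_jH_{ij}t_j\pmod{(\fm,t)^2}
\qquad\text{and}\qquad
\frac{\partial w_\tau}{\partial s_i}=x_i+\sum_jH_{ij}s_j+O(2)\,.
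\end{equation}

\subsection{Critical values}

Let $\tau$ be nondegenerate. By Lemma~\ref{lem:gradient}, the critical points of $w_\tau$ in the polydisc are the solutions of $g_1=\dots=g_r=1$. By \eqref{eq:linear} and Hensel's lemma there is exactly one. Its $t$-coordinates lie in $\fm$, and its $s$-coordinates are
\begin{equation}\label{eq:point}
s^0=-H^{-1}x+O(2)\,.
\end{equation}

\begin{definition}
The \emph{critical value} of $\tau$ is $\crit(\tau)=w_\tau(s^0)\in\bA$.
\end{definition}

Since the critical point is unique, $\crit$ commutes with base change, takes $\boxplus$ to addition, and satisfies $\crit(-\tau)=-\crit(\tau)$. If the linear term of $\tau$ is trivial, then $s^0=0$ and $\crit(\tau)=0$.

\begin{lemma}\label{lem:perturb}
Let $\tau$ be nondegenerate, and let $\delta\in L_2$ satisfy $v(w_\delta)\geq k$ for some $k\geq3$. Then $\tau+\delta$ has the same linear term and Hessian as $\tau$, and
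\[
\crit(\tau+\delta)=\crit(\tau)+w_\delta(s^0)+O(k+1)\,.
\]
\end{lemma}

\begin{proof}
The coefficients of $w_{\delta,2}$ lie in $\fm$, so the Hessian does not change. The gradient changes by $O(k-1)$. By \eqref{eq:linear}, the new critical point is $s^0+h$ with $h=O(k-1)$.

The divided derivatives of $w_\tau$ of order $j$ are $O(2-j)$, and those of order one vanish at $s^0$. Taylor's formula therefore gives $w_\tau(s^0+h)=w_\tau(s^0)+O(2k-2)$. It also gives $w_\delta(s^0+h)=w_\delta(s^0)+O(2k-2)$. Finally, $2k-2\geq k+1$.
\end{proof}

Suppose that $\tau$ is atomic and nondegenerate. Then the entries of $-H^{-1}x$ are parameters. So for $\delta\in L_k$ with $k\geq3$, Lemmas~\ref{lem:denominators} and~\ref{lem:perturb} give
\begin{equation}\label{eq:first}
\crit(\tau+\delta)-\crit(\tau)=\delta_k(-H^{-1}x)+O(k+1)\,.
\end{equation}
The first term on the right is a form of degree $k$. It vanishes only if $\delta_k\equiv0$ modulo $\fm$, and every form of degree $k$ arises in this way.

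\subsection{The leading term and the prime 3}

Now let $R=E$. Let $\Ha\in\kappa$ be the Hasse invariant, that is, the reduction of $v_1u^{1-p}$, where $v_1$ is the coefficient of the $p$th power in the $p$-series. It is nonzero exactly when $n=1$, and it equals $1$ for $p$-adic K-theory with its Bott element.

\begin{proposition}\label{prop:leading}
There is an additive map $\Phi$ from $\fm^2/\fm^3$ to the degree $2$ part of the associated graded ring of $\bA$ such that
\[
\crit(\tau)=\Phi(q_\tau)+O(3)
\]
for every nondegenerate twist with linear term $(1+z_1,\dots,1+z_n)$. If $p\geq5$, then $\Phi$ is the inclusion. If $p=3$, then
\[
\ker\Phi=\{\,hz_1^2: h\in\kappa,\ h=\Ha\cdot h^3\,\}\,.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:point}, we have $(w_{\tau,1}+w_{\tau,2})(s^0)=q_\tau+O(3)$. For $p\geq5$, Lemma~\ref{lem:denominators} finishes the proof. Let $p=3$.

\emph{Step 1: the shape of the cubic term.}
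The polynomial $3w_{\tau,3}$ is integral, and the derivatives of $w_{\tau,3}$ are $O(2)$ by \eqref{eq:linear}. It follows that
\[
w_{\tau,3}=\tfrac13\sum_i\theta_is_i^3+O(3)\qquad\text{with }\theta_i\in\kappa\,.
\]
Restrict to the $i$th factor of $B$. By Lemma~\ref{lem:denominators}(2), adding a twist of order at least $2$ does not change $\theta_i$. So $\theta_i=\theta(a_i)$ only depends on $a_i$. Since $s^0_i=\partial q_\tau/\partial z_i+O(2)$, the required formula holds with
\[
\Phi(q)=q+z_1^{-1}\sum_i\theta(1+z_i)\Big(\frac{\partial q}{\partial z_i}\Big)^3\,.
\]

Suppose that $\Phi(q)=0$. As $\kappa$ is perfect, $z_1q$ is the cube of a linear form, which must then be a multiple of $z_1$. So $q=hz_1^2$ for some $h\in\kappa$. For such forms, $\Phi(q)=(h-\theta(4)h^3)z_1^2$. It remains to show that $\theta(4)=\Ha$.

\emph{Step 2: $\theta(4)$ is a universal multiple of $\Ha$.}
Stably and $3$-locally, $\bC P^3$ is $S^4\vee\Sigma^2C$, where $C$ is the cone on $\alpha_1$. Let $\tilde\alpha$ generate $\pi_4(\bS;\bZ/3^\infty)\cong\bZ/3$. The generator of $\pi_4C_{(3)}$ has degree $3$ on the top cell, and the image of $\tilde\alpha$ in $\pi_4(C;\bZ/3^\infty)$ is $\pm\frac13$ times this generator. So for a twist of rank one with linear term $a$, the coefficient of $w_{\tau,3}$ modulo $R_0$ is, up to a universal sign,
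\[
\tilde\alpha\cdot a\in\pi_4(\gl_1E;\bZ/3^\infty)=\pi_4E\otimes\bZ/3^\infty\,.
\]

The unit $a=4$ comes from $\gl_1\bS_{(3)}$. Hence $\tilde\alpha\cdot4$ comes from $\pi_4(\gl_1\bS_{(3)};\bZ/3^\infty)$. Homotopy groups with these coefficients only depend on the underlying space, so this group is $\pi_4(\bS;\bZ/3^\infty)$, compatibly with the map to $E$. Its generator maps to $\pm v_1/3$. Therefore $\theta(4)=\epsilon\cdot\Ha$ for some $\epsilon\in\bF_3$ that does not depend on $E$.

\emph{Step 3: $\epsilon=1$.}
Take $E=\KU^\wedge_3$. By \cite[Theorem~1.9]{Re}, there is a map of spectra $\ell:\gl_1E\to E$ that acts on $E^0(X)^\times$ by $\ell(a)=\frac13\log(a^3/\psi^3a)$, where $\psi^3$ is the Adams operation. So $\ell$ acts on $\pi_4$ by $1-3=-2$, and $\ell(4)=\frac23\log4\equiv2$ modulo $3$.

Applying $\ell$ to a twist of rank one with linear term $4$ gives a power series $\ell(4)t+f_2t^2+f_3t^3+\cdots$ over $\bZ_3$, where $t=e^s-1$. Let $w_{\tau,3}=cs^3$. Comparing coefficients of $s^3$ gives
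\[
-2c=\ell(4)/6+f_2+f_3\equiv\tfrac13\pmod{\bZ_3}\,.
\]
Hence $c\equiv\frac13$ and $\theta(4)=1$.
\end{proof}

\section{Atomic Algebras}

In this section $R$ is any base. We show that the form $q_\tau$ and the critical value only depend on the algebra $A_\tau$, and that together they determine it.

\subsection{Presentations}

Let $K$ be an atomic $R$-algebra, and let $\Mod_K$ be its category of right modules. Let $\cF(K)$ be the space of pairs $(\mathcal L,M)$, where $\mathcal L$ is a point of $B^2\GL_1(R)$ and $M\in\mathcal L\otimes\Mod_K$ is free of rank one. There is a fiber sequence
\[
B\GL_1(K)\longto\cF(K)\longto B^2\GL_1(R)\,,
\]
whose boundary map is induced by the unit of $K$. The unit is surjective on homotopy groups. So the odd homotopy groups of $\cF(K)$ vanish, and
\[
\pi_2\cF(K)=1+\fm\,,\qquad\pi_{2k}\cF(K)=\fm\cdot\pi_{2k-2}R\quad\text{for }k\geq2\,.
\]
In particular, maps to $\cF(K)$ extend over even cells without obstruction.

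By (T1), a pointed lift of $\tau$ to $\cF(K)$ is an object $M$ of $\TwMod(B,\tau)\otimes\Mod_K$ whose fiber at the base point is $K$. By (T2), this is the same as an algebra map $A_\tau\to K$. If $\tau$ is atomic, then such a map is an equivalence, and we call $\tau$ a \emph{presentation} of $K$.

\begin{lemma}\label{lem:presentation}
Let $\tau$ be an atomic twist and $K$ an atomic algebra. Then either $\tau$ is a presentation of $K$, or $K$ has a presentation $\tau+\delta$, where $\delta\in L_k$ for some $k\geq2$ and $\delta_k\not\equiv0$ modulo $\fm$. In particular, $K$ has a presentation for any choice of parameters $x_1,\dots,x_N$.
\end{lemma}

\begin{proof}
The linear term of $\tau$ defines a map from the $2$-skeleton of $B$ to $\cF(K)$. Extend it over $B$. The underlying twist is $\tau+\delta$ with $\delta\in L_2$.

Suppose that we have a map with underlying twist $\tau+\delta$, where $\delta\in L_k$ and $\delta_k\equiv0$ modulo $\fm$. Then $-\delta_k$ is a cochain with values in $\pi_{2k}\cF(K)$. Alter the map on the $2k$-cells by this cochain, and extend it again. The new underlying twist differs from $\tau$ by an element of $L_{k+1}$. If this process never stops, then the maps stabilize on each skeleton, and the limit is a lift of $\tau$.
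\end{proof}

\subsection{The critical locus}\label{sec:locus}

Let $\rho$ be a twist of any rank with a lift $M$ to $\cF(K)$. By (T1), the ring spectrum $\End(M)$ is the limit over $B$ of a local system with fiber $K$. Its Atiyah--Hirzebruch spectral sequence is concentrated in even degrees and collapses. So $\pi_*\End(M)=S[u^{\pm1}]$, where $S$ is a complete filtered ring with associated graded ring $\kappa[t]$. The action of untwisted local systems gives a surjection
\[
R^0(B)=R_0[[t]]\longto S\,.
\]
Let $I$ be its kernel.

\begin{lemma}\label{lem:locus}
All elements $g_i-1$ belong to $I$. If the $x_i$ for $i$ in some subset are parameters, then the corresponding elements $g_i-1$ generate $I$.
\end{lemma}

\begin{proof}
The sphere of twists that defines $g_i$ is obtained by translating $\rho$ along $B$. Translating the lift as well, we see that $g_i$ comes from $\pi_2\Map(B,\cF(K))$. So it is killed by the boundary map to the fundamental group of the space of lifts of $\rho$. This group is $S^\times$, and the boundary map is, up to inversion, the action of $R^0(B)^\times$ on $M$. Hence $g_i$ maps to $1$ in $S$.

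Divide $R_0[[t]]$ by the elements $g_i-1$ for $i$ in the given subset. The result is $t$-adically complete. Its associated graded ring is a quotient of $R_0[t]/(x_i)=\kappa[t]$, and it surjects onto that of $S$. So the map to $S$ is an isomorphism.
\end{proof}

\begin{proposition}\label{prop:invariance}
Let $\tau$ and $\tau'$ be presentations of $K$. If $\tau$ is nondegenerate, then so is $\tau'$, and we have $q_\tau=q_{\tau'}$ and $\crit(\tau)=\crit(\tau')$.
\end{proposition}

\begin{proof}
Write $B$ and $B'$ for the base spaces of the two twists. The two lifts give a map $B\vee B'\to\cF(K)$, which extends to $B\times B'$. Let $\rho$ be the underlying twist, with coordinates $(t,t')$ and units $g_i$ and $g'_i$. By Lemma~\ref{lem:locus}, each of the families $g_i-1$ and $g'_i-1$ generates $I$.

Write $x'=\Gamma x$ in $\fm/\fm^2$, with $\Gamma\in\GL_N(\kappa)$. The image of $I$ in $(\fm,t,t')/(\fm,t,t')^2$ projects isomorphically to $\fm/\fm^2$. By \eqref{eq:linear}, the last $N$ rows of $H_\rho$ are therefore $\Gamma$ times the first $N$ rows. As $H_\rho$ is symmetric, we get $H_{\tau'}=\Gamma H_\tau\Gamma^T$. This proves the first two claims.

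Since $H_\tau$ is invertible, the equations $g_i=1$ can be solved for $t$. Thus $I$ is the ideal of a graph $t=\varphi(t')$, where the components of $\varphi$ lie in $R_0[[t']]$ and have constant terms in $\fm$. By Lemma~\ref{lem:gradient}, all partial derivatives of $w_\rho$ vanish along this graph. So $w_\rho(\varphi(t'),t')$ is an element of $\bA\langle t'\rangle$ with zero derivatives, and hence is constant.

Let $t^0$ and $t'^0$ be the critical points of $\tau$ and $\tau'$. The point $(t^0,0)$ solves the equations $g_i=1$, and the point $(0,t'^0)$ solves the equations $g'_i=1$. So both lie on the graph. The values of $w_\rho$ at these two points are $\crit(\tau)$ and $\crit(\tau')$.
\end{proof}

We may therefore speak of a \emph{nondegenerate} atomic algebra $K$, and write $q_K$ and $\crit(K)$. The form $q_K$ is a nondegenerate quadratic form in the parameters. Every nondegenerate form occurs.

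\begin{proposition}\label{prop:azumaya}
An atomic $E$-algebra is Azumaya if and only if it is nondegenerate.
\end{proposition}

\begin{proof}
Let $\tau$ be a presentation of $K$. Then $\TwMod(B,\tau)\otimes\Mod_K$ is the category of $K$-bimodules, and $M$ is the diagonal bimodule. By Lemma~\ref{lem:locus} and \eqref{eq:linear}, the map $\pi_0E\to S=\pi_0E[[t]]/(g_i-1)$ is an isomorphism if and only if $H_\tau$ is invertible. So nondegeneracy means that $\End(M)\simeq E$. This holds if $K$ is Azumaya, since $M$ then corresponds to $E$ under the Morita equivalence between $\End_E(K)$ and $E$.

Conversely, suppose that $\End(M)\simeq E$. By the projection formula, the free bimodule is $i_!E\otimes M$. The untwisted local system $i_!E$ is a tensor product of fibers of Euler classes, so it lies in the thick subcategory generated by the constant system. Hence the free bimodule lies in the thick subcategory generated by $M$. On that subcategory, $\map(-,M)$ is a contravariant equivalence onto perfect $E$-modules. It takes the free bimodule to $K$, and the induced map on endomorphisms is $K\otimes K^{\op}\to\End_E(K)$.
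\end{proof}

\subsection{Classification}

\begin{proposition}\label{prop:classification}
Let $K$ and $K'$ be nondegenerate atomic $R$-algebras with $q_K=q_{K'}$. Then either $K\simeq K'$, or
\[
\crit(K')-\crit(K)=f+O(k+1)
\]
for a nonzero form $f$ of some degree $k\geq3$. In particular, the pair $(q_K,\crit(K))$ determines $K$.
\end{proposition}

\begin{proof}
Let $\tau$ be a presentation of $K$. If it is not a presentation of $K'$, take $\delta$ as in Lemma~\ref{lem:presentation}. If $k=2$, then $\tau+\delta$ and $\tau$ have the same linear term and different Hessians, which contradicts $q_K=q_{K'}$. So $k\geq3$, and \eqref{eq:first} applies.
\end{proof}

\section{The Critical Value of a Brauer Class}

In this section we prove Theorem~\ref{thm:A}. Until Section~\ref{sec:descent}, the field $\kappa$ is algebraically closed.

\subsection{Tensor products}

The following result is an analogue of the splitting lemma in singularity theory, combined with Kn\"orrer periodicity. We use three factors so that the Clifford algebra that splits off has even rank.

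\begin{proposition}\label{prop:triple}
Let $K_1$, $K_2$, $K_3$ be atomic Azumaya $E$-algebras such that $q_{K_1}+q_{K_2}+q_{K_3}$ is nondegenerate. Then there is an atomic Azumaya algebra $K$ with
\[
[K]=[K_1]+[K_2]+[K_3]\qquad\text{and}\qquad\crit(K)=\crit(K_1)+\crit(K_2)+\crit(K_3)\,.
\]
\end{proposition}

\begin{proof}
Let $R=E[[y_1,\dots,y_{2n}]]$.

\emph{Step 1: deforming the product to an atomic algebra.}
Let $\rho_0$ be the external sum of presentations of the $K_i$, regarded as a twist of rank $3n$ over $R$. Add to it a $J$-twist with linear term $(1,\dots,1,1+y_1,\dots,1+y_{2n})$. The result is an atomic twist over $R$ with the same Hessian as $\rho_0$. Its Thom algebra $\widetilde K$ is therefore atomic and nondegenerate. Setting $y=0$ takes
\[
\widetilde K\ \text{ to }\ K_1\otimes K_2\otimes K_3\,,\qquad
q_{\widetilde K}\ \text{ to }\ \sum_i q_{K_i}\,,\qquad
\crit(\widetilde K)\ \text{ to }\ \sum_i\crit(K_i)\,.
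\]
Since $\sum_iq_{K_i}$ is nondegenerate, we can complete the square. This gives $x=(x_1,\dots,x_n)$ in $R_0$, with $x_i\equiv z_i$ modulo $J$, such that
\[
q_{\widetilde K}=q'(x)+q''(y)
\]
for nondegenerate forms $q'$ and $q''$.

\emph{Step 2: finding a split presentation.}
Write the base space as $B'\times B''$, with factors of ranks $n$ and $2n$. Call a twist $\rho$ over $R$ \emph{split} if it is nondegenerate, has linear term $(1+x,1+y)$, satisfies $q_\rho=q_{\widetilde K}$, and becomes an external sum at $y=0$. Split twists exist: take an external sum with the required linear term and Hessian. All split twists have the same Hessian $H$, which is block diagonal.

Let $\rho$ be split, and suppose that it is not a presentation of $\widetilde K$. By Proposition~\ref{prop:classification}, we have $\crit(\widetilde K)-\crit(\rho)=f+O(k+1)$ for a nonzero form $f$ of degree $k\geq3$. Write
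\[
f=f_0(x)+\sum_jy_jf_j(x,y)\,.
\]
By \eqref{eq:point}, the critical point of $\rho$ is $-H^{-1}(x,y)+O(2)$. As $H$ is block diagonal, there is a twist $\delta\in L_k$, pulled back from $B'$, whose leading coefficient takes the value $f_0+O(k+1)$ at this point. There is also a $J$-twist $\delta'\in L_{k-1}$ whose leading coefficient takes the value $\sum_jy_jf_j+O(k+1)$ there.

By Lemmas~\ref{lem:denominators}(2) and~\ref{lem:perturb}, the twist $\rho+\delta+\delta'$ has the same linear term and Hessian as $\rho$, and its critical value is $\crit(\widetilde K)+O(k+1)$. It is split, because $\delta'$ vanishes at $y=0$.

Now iterate. The orders of the corrections tend to infinity, so the process stops or converges. By Lemma~\ref{lem:perturb}, we end with a split twist $\rho$ such that $\crit(\rho)=\crit(\widetilde K)$. By Proposition~\ref{prop:classification}, this is a presentation of $\widetilde K$.

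\emph{Step 3: setting $y=0$.}
The twist $\rho$ becomes $\tau\boxplus\sigma$, where both summands are nondegenerate, $\tau$ is atomic, and $\sigma$ has trivial linear term. In particular $\crit(\sigma)=0$. Put $K=A_\tau$. Then
\[
K_1\otimes K_2\otimes K_3\simeq K\otimes A_\sigma\qquad\text{and}\qquad\sum_i\crit(K_i)=\crit(K)\,.
\]
The algebra $K$ is Azumaya by Proposition~\ref{prop:azumaya}. A tensor product of two maps between nonzero perfect modules is an equivalence only if both maps are, as one checks in $F$-homology. So $A_\sigma$ is Azumaya too. By \eqref{eq:koszul} it is free of rank $2^{2n}$, which is a square. Hence $[A_\sigma]=0$ by Lemma~\ref{lem:morita}(3).
\end{proof}

\subsection{Generators}

\begin{lemma}\label{lem:generic}
Given $\xi_1,\dots,\xi_m\in\Br'(E)$, there is an atomic Azumaya algebra $K$ such that each class $[K]+\xi_j$ is represented by an atomic algebra.
\end{lemma}

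\begin{proof}
Represent $\xi_j$ by an algebra $A_j$. For $\beta\in\kappa^{n\times n}$, let $K_\beta$ be an algebra structure on $F$ that extends the product $\mu_\beta$ of Theorem~\ref{thm:products}.

The ring $\pi_*(K_\beta\otimes A_j)$ is the fixed graded vector space $F_*A_j$, with structure constants that are polynomial in $\beta$. Being graded Azumaya is the nonvanishing of a determinant, so it is a Zariski open condition on $\beta$. It holds for $\beta=0$. The dimension is a square because $\xi_j\in\Br'(E)$. So on a nonempty open set, this ring is a graded matrix algebra.

Likewise, the map $K_\beta\otimes K_\beta^{\op}\to\End_E(K_\beta)$ is given on $F$-homology by a matrix that is polynomial in $\beta$. It is invertible for some $\beta$, by \eqref{eq:koszul} and Proposition~\ref{prop:azumaya}.

As $\kappa$ is infinite, these finitely many nonempty open sets have a common point $\beta$. Take $K=K_\beta$ and apply Lemma~\ref{lem:morita}(1).
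\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} for algebraically closed $\kappa$]
By Lemma~\ref{lem:generic}, each $\xi\in\Br'(E)$ can be written as $[K']-[K]$ with $K$ and $K'$ atomic. Put
\[
\crit(\xi)=\crit(K')-\crit(K)\,.
\]

To see that this is well defined, suppose that $[K_1']-[K_1]=[K_2']-[K_2]$. Since $\kappa$ is infinite, there is an atomic Azumaya algebra $K_0$ such that both $q_{K_0}+q_{K_1'}+q_{K_2}$ and $q_{K_0}+q_{K_2'}+q_{K_1}$ are nondegenerate. Apply Proposition~\ref{prop:triple} to these two triples. We get two atomic algebras with the same Brauer class. They are isomorphic by Lemma~\ref{lem:morita}(2), so they have the same critical value by Proposition~\ref{prop:invariance}. Thus
\[
\crit(K_1')+\crit(K_2)=\crit(K_2')+\crit(K_1)\,.
\]

For additivity, apply Lemma~\ref{lem:generic} to $\xi$ and $\xi+\xi'$. This gives $\xi=[K']-[K]$ and $\xi'=[K'']-[K']$, and the critical values telescope.

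The subgroup $\Br'(E)$ has index $2$, and $\bA$ is a $\bQ$-vector space. So $\crit$ extends uniquely to $\Br(E)$, by the formula $\crit(\xi)=\frac12\crit(2\xi)$. For an atomic Azumaya algebra $K=A_\tau$, we have $2[K]=[A_\tau]-[A_{-\tau}]$ by (T3), and so $\crit([K])=\crit(\tau)$. Uniqueness follows from Lemma~\ref{lem:generic}.
\end{proof}

\subsection{General residue fields}\label{sec:descent}

Now let $\kappa$ be any perfect field of characteristic $p$. The Galois group of $\bar\kappa/\kappa$ acts on $\bar E$ by $\bE_\infty$-maps under $E$. The homomorphism $\crit$ on $\Br(\bar E)$ is equivariant, since it is so on atomic classes. Hence the composite
\[
\Br(E)\longto\Br(\bar E)\xrightarrow{\crit}\bA_{\bar E}
\]
lands in the invariant subring $\bA_E$. It has the required values on atomic algebras, because critical values commute with base change. This completes the proof of Theorem~\ref{thm:A}.

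\begin{lemma}\label{lem:injective}
The map $\Br'(E)\to\Br'(\bar E)$ is injective.
\end{lemma}

\begin{proof}
Let $[A]$ be in the kernel, and let $K$ be an atomic Azumaya $E$-algebra. By Lemma~\ref{lem:morita}(1), the ring $\pi_*(K\otimes A)\otimes_\kappa\bar\kappa$ is a graded matrix algebra. So $\pi_*(K\otimes A)$ is graded Azumaya, of square dimension. Let $D$ be a free Azumaya algebra that lifts the inverse of its class in $\BW(\kappa)$. Then $K\otimes A\otimes D$ is Morita equivalent to an atomic algebra $K'$.

We have $[\bar D]=0$ by Lemma~\ref{lem:morita}(3), so $\bar K'\simeq\bar K$. Therefore $K$ and $K'$ have the same quadratic form and the same critical value. By Proposition~\ref{prop:classification} they are isomorphic. Hence $[A]=-[D]$. Since $[A]\in\Br'(E)$, the class of $D$ in $\BW(\kappa)$ is trivial, and $[D]=0$.
\end{proof}

\begin{rmk}
Rescaling $u$ by a unit rescales $\crit$ by the same unit. So $u^{-1}\crit$, with values in $\bA\otimes_{\pi_0E}\pi_{-2}E$, is independent of $u$ and natural for automorphisms of $E$. Thus Theorem~\ref{thm:B} also describes the action of the Morava stabilizer group on $\Br(E)$ modulo torsion.
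\end{rmk}

\section{The Structure of the Brauer Group}

In this section we compute the kernel and the image of $\crit$, and we prove Theorems~\ref{thm:B} and~\ref{thm:C}. The homomorphism $\crit$ vanishes on the torsion group $\BW(\kappa)$, so it suffices to study it on $\Br'(E)$.

\subsection{The image}

\begin{proof}[Proof of Theorem~\ref{thm:B}(2)]
We first determine which leading terms can occur. Over $\bar\kappa$, every element of $\cV$ is a difference $\crit(K')-\crit(K)$. By Proposition~\ref{prop:leading}, it equals $\Phi(q_{K'}-q_K)+O(3)$. Suppose that it is nonzero and has valuation $k\geq3$. If $n\geq2$ or $p\geq5$, then $\Phi$ is injective, so $q_{K'}=q_K$. The leading term is then a form of degree $k$, by Proposition~\ref{prop:classification}. If $n=1$, then every leading term of degree $k$ is a form. Over $\kappa$, the same conclusions follow by taking Galois invariants.

Conversely, every form of degree $k\geq3$ occurs, by \eqref{eq:first}. If $p\geq5$, then every quadratic form occurs. Indeed, the leading terms of degree $2$ form a group that contains all differences of nondegenerate forms, and these differences generate all quadratic forms.

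It remains to show that $\cV$ is closed. Fix a nondegenerate atomic twist $\tau$, and let $c$ be an element of the closure of $\cV$ with $v(c)\geq3$. For any $\delta\in L_3$, the difference
\[
c-\big(\crit(\tau+\delta)-\crit(\tau)\big)
\]
lies in the closure of $\cV$ and has valuation $k\geq3$. If it is nonzero, then its leading term is a form. By \eqref{eq:first}, we can remove this term by adding an element of $L_k$ to $\delta$. In the limit we obtain $\delta\in L_3$ with
\begin{equation}\label{eq:onto}
c=\crit(\tau+\delta)-\crit(\tau)\in\cV\,.
\end{equation}
Every element of the closure of $\cV$ differs from an element of $\cV$ by such a $c$. So $\cV$ is closed.
\end{proof}

When $n=1$, the last argument solves \eqref{eq:onto} for every $c\in p^3W(\kappa)$. If also $p\geq5$, then we conclude that $\cV=p^2W(\kappa)$.

\subsection{The kernel}

\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
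We compute the kernel of $\crit$ on $\Br'(E)$. It will turn out to be finite. As $\bA$ is torsion-free, this also shows that the kernel of $\crit$ is the torsion subgroup.

Suppose first that $\kappa$ is algebraically closed. Let $\xi_1,\dots,\xi_m$ be distinct elements of the kernel. By Lemma~\ref{lem:generic}, we can write $\xi_j=[K_j]-[K]$ with the same $K$ for all $j$. The algebras $K_j$ are pairwise non-isomorphic and have the same critical value as $K$. So the forms $q_{K_j}-q_K$ are distinct, by Proposition~\ref{prop:classification}. They lie in $\ker\Phi$, by Proposition~\ref{prop:leading}. Hence the kernel is trivial unless $p=3$ and $n=1$, and in that case it has at most three elements. By Lemma~\ref{lem:injective}, the same bounds hold for every $\kappa$.

Now let $p=3$ and $n=1$, and suppose that $\Ha=h^{-2}$ for some $h\in\kappa$. Choose twists with linear term $4$ and quadratic forms $\pm hz_1^2$. By Proposition~\ref{prop:leading}, their critical values lie in $27W(\kappa)$. Using \eqref{eq:onto}, we can make these values zero without changing the quadratic forms. We obtain atomic Azumaya algebras $K_+$ and $K_-$ with
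\[
q_{K_\pm}=\pm hz_1^2\qquad\text{and}\qquad\crit(K_\pm)=0\,.
\]
They are not isomorphic, even over $\bar\kappa$, since their quadratic forms differ. So $[\bar K_+]-[\bar K_-]$ is a nonzero element of $\Br'(\bar E)$, by Lemma~\ref{lem:morita}(2). Hence the component of $[K_+]-[K_-]$ in $\Br'(E)$ is a nonzero element of the kernel, and the kernel is $\bZ/3$.

Finally, suppose that $\Ha$ is not a square in $\kappa$. Construct $K_\pm$ over $\bar\kappa$. Some Galois automorphism sends $h$ to $-h$, and by Proposition~\ref{prop:classification} it exchanges $K_+$ and $K_-$. It therefore acts by $-1$ on the kernel over $\bar\kappa$. So the kernel over $\kappa$ is trivial, by Lemma~\ref{lem:injective}.
\end{proof}

\subsection{Finite residue fields}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The graded pieces of $\cV$ are finite. In degree $2$ this holds because $z_1$ times a leading term is a cubic form over $\kappa$. Being closed in $\bA$, the group $\cV$ is thus a countably based, torsion-free, abelian pro-$p$ group. Its Pontryagin dual is a countable divisible $p$-group, so $\cV$ is a product of at most countably many copies of $\bZ_p$.

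If $n=1$, then $p^3W(\kappa)\subset\cV\subset p^2W(\kappa)$, so there are $f$ copies. If $n\geq2$, then the $\bF_p$-vector spaces $\fm^k/\fm^{k+1}$ are subquotients of $\cV$ of unbounded dimension, so there are infinitely many.

By Theorem~\ref{thm:B}, the group $\Br'(E)$ is either $\cV$ or an extension of $\cV$ by $\bZ/3$. Any extension of a torsion-free abelian group by a finite one splits.
\end{proof}

\begin{example}[$p$-adic K-theory]
For $E=\KU^\wedge_p$, the Hasse invariant is $1$. The group $\BW(\bF_p)$ is $\bZ/4$ if $p\equiv3$ modulo $4$, and it is $(\bZ/2)^2$ otherwise. The resulting Brauer groups are listed in Table~\ref{table:KU}. At the prime $3$, exactly two atomic Azumaya algebras have critical value zero. The difference of their classes has a nonzero component of order $3$, so $\Br'(\KU^\wedge_3)$ is not isomorphic to $\fm^2$.
\end{example}

\begin{table}[h!]
\centering
\begin{tabular}{c|c}
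$p$ & $K(1)$-local Brauer group of $\KU^\wedge_p$\\
\hline
$p=3$ & $\bZ/12\times\bZ_3$\\
$p\equiv1\pmod4$ & $(\bZ/2)^2\times\bZ_p$\\
$p\equiv3\pmod4$, $p>3$ & $\bZ/4\times\bZ_p$
\end{tabular}
\caption{The Brauer group of $p$-adic K-theory at odd primes.}
\label{table:KU}
\end{table}

\end{document}
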